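# SEMI-STABLE MODELS OF SIEGEL VARIETIES OF ARBITRARY GENUS WITH LEVEL STRUCTURES OF TYPE Γ₀(p) AND Γ(p)

Claude

*Autonomous unpublished manuscript*

## 0. — Introduction

Let $p$ be a prime, $N\ge3$ an integer prime to $p$, and $g\ge1$. The Siegel variety of level $\Gamma_0(p)\cap\Gamma(N)$ has a model $\mathcal S(g,N,p)$ over $\mathbb Z_p$, whose singularities are those of the local model $\mathbb M_g$. Genestier [G] blows up the Lagrangian Grassmannian along the strict transforms of the Schubert varieties of its special fibre, in order of increasing dimension. For $g\le3$ he proves that the resulting scheme $\widetilde{\mathcal L}_g$ is a semi-stable resolution of $\mathbb M_g$, and he asks about larger $g$. We first answer this question.

**THEOREM A.** — *For every $g$, the scheme $\widetilde{\mathcal L}_g$ is semi-stable and its birational map to $\mathbb M_g$ is a morphism. Hence $\mathcal S(g,N,p)$ has a projective semi-stable resolution over $\mathbb Z_p$.*

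The main result passes from Iwahori level to principal level, and from the open variety to its compactifications. Let $Y$ be the Siegel variety of principal level $Np$, viewed over $\mathbb Q_p$. Choose a smooth projective $\mathrm{GL}_g(\mathbb Z)$-admissible fan. It defines a toroidal compactification $\overline Y$ of $Y$, and a compactification $\overline{\mathcal S}$ over $\mathbb Z_p$ in level $N$ [FC].

**THEOREM B.** — *The following hold for every $g$ and every prime $p$, including $p=2$.*

*1) $\overline Y$ has a regular projective model $\overline{\mathcal X}$ over $\mathbb Z_p$, to which the action of $\mathrm{GSp}_{2g}(\mathbb F_p)$ and the map to $\overline{\mathcal S}$ extend. The reduced special fibre and the boundary together form a normal crossings divisor, for which $\overline{\mathcal X}$ is log smooth over $\mathbb Z_p$.*

*2) For some $e\ge1$, $\overline Y$ has a projective semi-stable model over $\mathbb Z_p[p^{1/e}]$, in which the special fibre and the boundary again form a normal crossings divisor.*

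*3) Assertion 1) is false in every principal level $Np^a$ with $a\ge2$.*

Thus log smooth reduction over $\mathbb Z_p$ is decided for all these principal levels. Semi-stable reduction for $a\ge2$ is not proved here. The integer $e$ is not made explicit, and we do not claim that it is prime to $p$.

At Iwahori level, the case $g=2$ is due to de Jong (see [G]), and Faltings [Fa] gave toroidal resolutions in small rank. Regular models at maximal parahoric level are constructed in [YZZ], and models of $\Gamma_1(p)$-type in [PR]. For $g=1$, parts 1) and 2) of Theorem B rest on the Katz–Mazur model [KM]; see [Te] for log smoothness. In higher dimension, the closest earlier works at principal level are Yoshida's model of the Lubin–Tate space [Y] and Takaya's depth-zero models of local Shimura varieties [Ta].

Here is the idea of the proofs. The slices to the Schubert cells are cones, so a blow-up reproduces the same situation in smaller codimension; this principle is that of MacPherson and Procesi [MP]. It gives Theorem A. It also resolves the product of two degenerating symplectic matrices. Intersecting with the graph of Frobenius, as Lafforgue does for $\mathrm{PGL}_r$ [L], we obtain a smooth partial compactification $Z$ of the Lang isogeny. This variety of characteristic $p$ serves as a local model in level $\Gamma(p)$. We transfer its local structure to mixed characteristic by means of Breuil–Kisin modules.

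Section 2 contains the constructions, Section 3 the transfer, and Section 4 the compactification.

## 1. — Notation and recollections

**1.1.** — Put $k=\overline{\mathbb F}_p$, $W=W(k)$ and $d=g(g+1)/2$. The absolute Frobenius is $F$. The letter $C$ denotes a complete algebraically closed extension of $W[1/p]$, with integers $O_C\supset\mathfrak m$ and residue field $\kappa$. Its tilt is $C^\flat\supset O^\flat\supset\mathfrak m^\flat$. We write $\theta:W(O^\flat)\to O_C$ for Fontaine's map, $x^\sharp=\theta([x])$, and $\|\cdot\|$ for the largest absolute value of the entries of a matrix.

A level $n$ structure is a symplectic similitude of $(\mathbb Z/n)^{2g}$ onto the $n$-torsion. Let $\mathcal S$ be the moduli scheme of level $N$ over $\mathbb Z_p$, with universal abelian scheme $\mathcal A$. Let $\mathcal X_0$ be its normalization in $Y$. The level $p$ structure extends to a homomorphism $\eta:\mathbb F_p^{2g}\to\mathcal A[p]$ over $\mathcal X_0$.

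Let $O$ be the strict local ring of an excellent flat $\mathbb Z_p$-scheme at a point of its special fibre. We consider the following property.

**(T)** *$O$ is regular and $p=u\,x_0^{n_0}\cdots x_r^{n_r}$, where $u$ is a unit, the $n_i$ are positive, and the $x_i$ belong to a regular system of parameters. If $p$ divides all the $n_i$, the ring $(O/(x_0,\dots,x_r))[T]/(T^p-u)$ is regular.*

For schemes of finite type over $\mathbb Z_p$ or $W$, the last condition means that $du$ does not vanish on the stratum $x_0=\dots=x_r=0$. By [Ka, 3.5], (T) then means regular and log smooth, for the log structures given by the special fibres. It is therefore an open condition.

Under a regular morphism, (T) holds at a point if and only if it holds at its image. Indeed, regularity ascends and descends. Moreover a prime factor of $p$ stays prime in the upper strict local ring, because normalization commutes with regular base change.

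We also use the following theorem [dJ, 7.4.1].

**(J)** *A normal flat complete noetherian local $W$-algebra with residue field $k$ is the ring of functions bounded by $1$ on its analytic generic fibre. In particular this fibre is connected.*

**1.2.** — Let $G=\mathrm{GSp}_{2g}$ over $\mathbb Z_p$, for the antidiagonal form $J$ of [G]. Its multiplier is $c$, and $h^\dagger=J^{-1}\,{}^th\,J$, so that $h^\dagger h=c(h)$. Let $B$ be the lower triangular Borel subgroup, whose roots we call positive. Let $\mathcal L$ be the Lagrangian Grassmannian.

Put $\mu(t)=\mathrm{diag}(1_g,t1_g)$. For a Weyl conjugate $\nu$ of $\mu$, let $\omega_\nu\in\mathcal L$ be the submodule of vectors fixed by $\nu$, and put
$$\Phi_\nu=\{\alpha>0:\langle\alpha,\nu\rangle=-1\},\qquad n(x)=\prod_{\alpha\in\Phi_\nu}u_{-\alpha}(x_\alpha).$$
The root groups with $\langle\beta,\nu\rangle=1$ generate a vector group, which acts simply transitively on a neighbourhood of $\omega_\nu$. The positive ones sweep out the cell $B\omega_\nu$, of codimension $|\Phi_\nu|$. The negative ones sweep out the slice $N_\nu=\{n(x)\omega_\nu\}$, on which $\nu$ acts by homotheties. This gives:

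(a) The action map $B\times N_\nu\to\mathcal L$ is smooth, and so is its restriction to each $B\times\{x_\alpha=1\}$.

(b) A geometric point of $N_\nu$ with $x\neq0$ lies in a cell of codimension $<|\Phi_\nu|$.

(c) One has $n(x)\omega_\nu+tO^{2g}=n(x)\nu(t)O^{2g}$ and $n(x)\nu(t)=\nu(\lambda)\,n(x/\lambda)\,\nu(t/\lambda)$.

Let $\Sigma$ be smooth over $\mathbb Z_p$ or $\mathbb F_p$. We call $\omega:\Sigma\to\mathcal L$ *transverse* at $s$ if, over that base, $B\times\Sigma\to\mathcal L$ is smooth at $(1,s)$. Locally $\omega=\beta\,n(x)\omega_\nu$, with $\beta$ a section of $B$ and $x(s)=0$. Transversality means that the $dx_\alpha$ are independent at $s$.

**1.3.** — A $\mathbb Z_p$-scheme with a given open subscheme, its *interior*, is *toroidal* if the pair is étale locally a toric scheme with its torus. Functions invertible on the interior are called *monomials*. They define a log structure, which is log smooth over $\mathbb Z_p$ with its *trivial* log structure. We need two examples with interior $G$.

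Let $\overline G$ be the closure of $G$ in $\mathrm M_{2g}\times\prod_i\mathbb P(\mathrm{End}\,\Lambda^i\mathbb Z_p^{2g})$. Gaussian elimination with symplectic pivoting covers it by the charts
$$\Omega=\{w\,u\,\delta\,u'\,w'\}.$$
Here $w,w'\in\mathrm{Sp}_{2g}(\mathbb Z)$ are fixed Weyl representatives, $u$ and $u'$ are lower and upper unipotent, and $\delta$ is diagonal. Each chart is an affine space, with coordinates those of $u,u'$ together with $\delta_1,\delta_2/\delta_1,\dots,\delta_{g+1}/\delta_g$. For $w=w'=1$ it is the locus where each leading principal minor generates the ideal of minors of its size.

Thus $\overline G$ is toroidal, with boundary $c=0$, and the action of $G\times G$ generates its logarithmic tangent bundle. We call $\delta$ *dominant* over a ring $O$ if its entries lie in $O$ and $\delta_1\mid\delta_2\mid\dots\mid\delta_{2g}$.

Let $\mathcal B$ be the scheme of matrices $b$ of rank $\ge g$ such that $b^\dagger b=bb^\dagger$ is a scalar $t=c(b)$. Block elimination gives charts isomorphic to $\mathbb A^d\times\mathrm{GL}_g\times\mathbb A^d\times\mathbb A^1_t$, on which $b=\gamma\mu(t)\gamma'$ with $\gamma,\gamma'$ symplectic. In particular $c:\mathcal B\to\mathbb A^1$ is smooth.

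**1.4.** — Let $H$ be a $p$-divisible group, or a finite flat commutative $p$-group, over a quasi-syntomic ring. For a bounded prism $(A,I)$ over that ring, Anschütz and Le Bras define an $A$-module $\mathbb D(H)$ with a Frobenius $\varphi$. It is a contravariant functor of $H\otimes A/I$. We use three facts.

**(D1)** [ALB, §4] For $X$ $p$-divisible, $\mathbb D(X)$ is projective of rank the height of $X$ and commutes with change of prism. One has $\mathbb D(X[p])=\mathbb D(X)/p$ and $\mathbb D(\mathbb Q_p/\mathbb Z_p)=A$. The cokernel of the linearization of $\varphi$ is projective over $A/I$, of rank $\dim X$. Cartier duality becomes duality with values in $\mathbb D(\mu_{p^\infty})$.

**(D2)** [ALB, §5.1] For the prism $W(O^\flat)$, the functor $(\mathbb D,\varphi)$ is fully faithful on finite flat groups over $O_C$ killed by $p$. For the prism $W(\kappa)$, it is faithful on those over $\kappa$.

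**(D3)** ([ALB, 4.74], [It, 7.3.4]) Let $\mathfrak S=W[[x_0,\dots,x_m]]$ with $\varphi(x_i)=x_i^p$, and let $E\in\mathfrak S$ have constant term $p$. Then $\mathbb D$ is an anti-equivalence from $p$-divisible groups over $\mathfrak S/E$ to finite free $\varphi$-modules over $\mathfrak S$ whose linearized Frobenius has cokernel killed by $E$.

Let $X$ be principally polarized of height $2g$. A *frame* is a basis of $\mathbb D(X)$ in which the pairing is $J$ times a generator of $\mathbb D(\mu_{p^\infty})$. The matrix $b$ of $\varphi$ in a frame lies in $\mathcal B(A)$, and $c(b)$ generates $I$. A homomorphism $\eta:\mathbb F_p^{2g}\to X[p]$ induces a map $\mathbb D(X)/p\to(A/p)^{2g}$, whose matrix $h$ satisfies
$$F(h)=hb.$$
Modulo $p$, a change of frame replaces $(h,b)$ by $(h\gamma,\gamma^{-1}bF(\gamma))$.

Over $O_C$, the points of $X[p]$ are the row vectors $v$ with $F(v)=vb$, and the Weil pairing is $\pm vJ^{-1}\,{}^tv'$. Hence $\eta$ is a level structure on the generic fibre if and only if $h\in G(C^\flat)$. In that case $|c(h)|^{p-1}=|p|$.

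## 2. — Resolutions of the local models

**2.1. Proof of Theorem A.** — Let $S_\ell$ be the scheme obtained after blowing up the Schubert varieties of codimension $>\ell$ in $\mathcal L_{\mathbb F_p}$. Thus $S_d=\mathcal L$ and $S_0=\widetilde{\mathcal L}_g$. Let $\omega$ be the universal Lagrangian, and put $M'=\omega+p\,\mathcal O^{2g}$.

We prove the following by descending induction on $\ell$. At a closed point of the special fibre of $S_\ell$, the local ring $O$ is regular and $p=t\,y_1\cdots y_r$, where the $y_i$ define the exceptional divisors through the point. Moreover, for some $\beta\in B(O[1/y_1\cdots y_r])$ with entries in $O$, one of the following holds:

(i) $t$ is a unit, the $y_i$ belong to a regular system of parameters, and $M'=\beta O^{2g}$;

(ii) $M'=\beta\,n(x)\nu(t)O^{2g}$ with $|\Phi_\nu|\le\ell$, and $(t,y_i,x_\alpha)$ belong to a regular system of parameters.

For $\ell=d$ this is 1.2, with $t=p$. Assume it for some $\ell>0$. Where $y_1\cdots y_r$ is invertible, $S_\ell\to\mathcal L$ is an open immersion, and in case (ii) we have $\omega\equiv\beta n(x)\omega_\nu$ modulo $p$. By (b), the next centre is therefore $\{t=x=0\}$ in case (ii) with $|\Phi_\nu|=\ell$. In all other cases it misses the point.

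At a closed point above this centre, let $\lambda\in\{t,x_\alpha\}$ generate the exceptional ideal. By (c),
$$p=(t/\lambda)\,\lambda\,y_1\cdots y_r,\qquad M'=\beta\nu(\lambda)\,n(x/\lambda)\,\nu(t/\lambda)O^{2g}.$$
If $t/\lambda$ is a unit, (i) holds. Otherwise $\lambda=x_{\alpha_0}$ for some $\alpha_0$, and $(t/\lambda,\lambda,y_i)$ belong to a regular system of parameters. On the smooth $\mathbb F_p$-scheme which they cut out, $x/\lambda$ is a smooth map to $\{x_{\alpha_0}=1\}$. By (a) and (b), $n(x/\lambda)\omega_\nu$ is transverse there, and its value lies in a cell of codimension $<\ell$. This gives (ii) and completes the induction. In particular $S_0$ is semi-stable.

On $S_0$ only $\nu=\mu$ occurs, so locally $M'=\beta O^{2g}$ with $\beta$ lower triangular. The lattices defining $\mathbb M_g$ are $V_i=V_0+p^{-1}D_i$ for $0\le i\le g$, where $D_i$ is spanned by the last $i$ basis vectors of $V_0=\mathbb Z_p^{2g}$. Multiplication by $p$ gives a map
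$$V_i\otimes O\longrightarrow O^{2g}/\omega .$$
Its cokernel is $O^{2g}/(M'+D_i\otimes O)$. This is the cokernel of the injective endomorphism induced by $\beta$ on $(V_0/D_i)\otimes O$, so it has projective dimension $\le1$. The image of the map is therefore free, and its kernel $\omega_i$ is a direct summand extending $\omega[1/p]$.

The closed conditions defining $\mathbb M_g$ hold for $(\omega_i)$ by flatness. We obtain the required morphism, which is Iwahori-equivariant by density. The descent to $\mathcal S(g,N,p)$ in [G, §4] uses nothing else. It gives a projective morphism, since a combination of the exceptional divisors is invariant and relatively ample. $\square$

*Remark*: Gora [Go] reports that the linear analogue fails for $\mathrm{Gr}(2,5)$. The sequence defined in his introduction stops before the blow-up of the Schubert divisor. That last blow-up is included in [G] and here.

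**2.2.** — We now apply the same procedure to a product of matrices. Let $G^3$ act on $\overline G\times\mathcal B$ by $(h,b)\mapsto(\gamma_1h\gamma_2,\gamma_2^{-1}b\gamma_3)$.

**PROPOSITION 2.2.1.** — *There is an equivariant projective modification $(h,b):\mathcal H\to\overline G\times\mathcal B$ such that $\mathcal H$ is toroidal with interior $G\times G$, and the product $hb$ extends to a log smooth morphism $\rho:\mathcal H\to\overline G$.*

*Proof*: Let $S$ be a toroidal modification with interior $G\times G$. Put $L=\mathcal O^{2g}$ and $M'=hbL$, and let $M$ be a locally free sheaf between them. Call $(S,M)$ *good* if, over the strict local ring $O$ of each point $s$, one can write
$$M=\gamma\delta\,O^{2g},\qquad M'=\gamma\delta\,(\omega+tO^{2g}).$$
Here $\gamma\in G(O)$, $\delta$ is dominant with monomial entries, $t$ is a monomial and $\omega\in\mathcal L(O)$. If $t(s)=0$, we also require $\omega$ to be transverse on the stratum $\Sigma$ through $s$.

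The pair $(\overline G\times\mathcal B,hL)$ is good, because $b\mapsto\mathrm{im}\,b$ is a smooth map from $\{t=0\}\subset\mathcal B$ to $\mathcal L$.

*Step 1: normal form.* Suppose that $t(s)=0$. Let $Q\supset B$ be the parabolic whose Levi roots are the $\alpha$ with $\alpha(\delta)\in O^\times$. As $\delta Q(O)\delta^{-1}\subset G(O)$, we may translate $\omega$ by $Q(O)$. This preserves the smoothness of $Q\times\Sigma\to\mathcal L$.

Let $B\omega_\nu$ be the open cell of the orbit $Q\omega(s)$. We may then assume $\omega=n(x)\omega_\nu$ with $x(s)=0$. By (b), $\alpha(\delta)$ vanishes at $s$ for all $\alpha\in\Phi_\nu$. So $\mathrm{Lie}\,Q$ and $\mathrm{Lie}\,B$ have the same image in $T_{\omega_\nu}\mathcal L$, and the $dx_\alpha$ are independent on $\Sigma$. Let $P$ be the monoid of monomials of $O$ modulo units. An étale neighbourhood of $s$ is then smooth over $\mathrm{Spec}\,\mathbb Z_p[P][x_\alpha]$.

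*Step 2: the centre.* Let $\mathfrak g_M$ be the sheaf of sections of $\mathfrak g=\mathrm{Lie}\,G$ over the interior which preserve $M$. Define $\mathfrak g_L$ and $\mathfrak g_{M'}$ likewise, and put
$$\mathcal E=\mathfrak g_M/(\mathfrak g_M\cap\mathfrak g_L+\mathfrak g_M\cap\mathfrak g_{M'}).$$
In any presentation as above, $\mathcal E$ is the cokernel of the infinitesimal action
$$\mathrm{Lie}\,B\ \oplus\ \bigoplus_{\alpha>0}\alpha(\delta)\,\mathfrak g_{-\alpha}\longrightarrow T_\omega\mathcal L\otimes O/t .$$
Take the normal form, and use the chart of 1.2 around $\omega_\nu$. The positive translations remove the directions of the cell, leaving generators $e_\alpha$ for $\alpha\in\Phi_\nu$. The negative translations give the relations $\alpha(\delta)e_\alpha$. We also have the relations $te_\alpha$, and $\nu$ gives $\sum x_\alpha e_\alpha$. The remaining relations come from the stabilizer of $\omega_\nu$, so their coefficients lie in $(x)$. Hence the fibre of $\mathcal E$ at $s$ has dimension $\ell(s)=|\Phi_\nu|$. If $\ell(s)>0$, then
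$$\mathrm{Fitt}_{\ell(s)-1}\,\mathcal E=(t,\ \alpha(\delta),\ x_\alpha)_{\alpha\in\Phi_\nu}.$$

*Step 3: the blow-up.* Suppose that the largest fibre dimension $\ell$ of $\mathcal E$ is positive. Let $S_1$ be the normalized blow-up of $\mathrm{Fitt}_{\ell-1}\mathcal E$. Let $(\lambda)$ be the exceptional ideal, and put $M_1=M'+\lambda M$. Nothing changes away from the centre. Above it, (c) gives a presentation with
$$\delta'=\delta\nu(\lambda),\qquad\omega'=n(x/\lambda)\omega_\nu,\qquad t'=t/\lambda .$$
The element $\delta'$ is dominant because $\lambda\mid\alpha(\delta)$ for $\alpha\in\Phi_\nu$.

We compute the blow-up on $\mathrm{Spec}\,\mathbb Z_p[P][x_\alpha]$. A chart with $\lambda\in P$ is the product of a toric scheme with the affine space of the $x_\alpha/\lambda$. A chart with $\lambda=x_{\alpha_0}$ is the product of a toric scheme, on which $\lambda$ is a new monomial, with the affine space of the other $x_\alpha/\lambda$. Since $\lambda\mid t$, the toric boundary is in both cases the inverse image of the old boundary. So $S_1$ is toroidal, and $(S_1,M_1)$ is good by (a).

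The new sheaf $\mathcal E$ has all fibres of dimension $<\ell$. Indeed, above the centre one of $t/\lambda$, $x_\alpha/\lambda$, $\alpha(\delta)/\lambda$ is a unit. In the first case the fibre is zero. In the second case apply (b). If neither occurs, some $\alpha(\delta')$ with $\alpha\in\Phi_\nu$ is a unit, and this removes the generator $e_\alpha$.

After at most $d$ steps we reach a scheme $\mathcal H$ on which $\mathcal E=0$. At each point either $M'=M$, or $M'=\gamma\delta\mu(t)O^{2g}$. Hence $hb\in G(O)\delta''G(O)$ with $\delta''$ dominant, and $\rho$ is a morphism.

The construction is canonical and commutes with smooth base change, so it is equivariant. The logarithmic differential of $\rho$ is onto, because $G\times G$ generates the logarithmic tangent bundle of $\overline G$. Thus $\rho$ is log smooth [Ka, 3.12]. $\square$

**2.3.** — On a chart $\Omega$ of $\overline G$, let $\widetilde F$ be the lift of Frobenius which raises the coordinates to the $p$-th power. Let $\mathcal Z_\Omega$ be the equalizer of $\rho$ and $\widetilde F\circ h$ on $h^{-1}(\Omega)$, in the category of fine saturated log schemes. It is finite over $h^{-1}(\Omega)$.

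**LEMMA 2.3.1.** — *For all $a$, the scheme $\mathcal Z_\Omega\otimes\mathbb Z/p^a$ is log smooth over $\mathbb Z/p^a$.*

*Proof*: It suffices to lift a point along a strict affine thickening whose ideal $I$ satisfies $I^2=pI=0$. Lifts to $\mathcal H$ exist. They all have the same image $\psi$ under $\widetilde F\circ h$, since $(x+\epsilon)^p=x^p$ for $\epsilon\in I$. As $\rho$ is log smooth, one of them has image $\psi$ under $\rho$. $\square$

The special fibres of the $\mathcal Z_\Omega$ glue to a log smooth $\mathbb F_p$-scheme $Z_0$. Its interior is $G$, embedded by $h\mapsto(h,h^{-1}F(h))$. It is projective over $\mathcal B_{\mathbb F_p}$, because the equation $F(h)=hb$ defines a subscheme of $\mathrm M_{2g}\times\mathcal B$ which is finite over $\mathcal B_{\mathbb F_p}$. Right translation by $G$ and left translation by $G(\mathbb F_p)$ extend to $Z_0$.

Let $Z\to Z_0$ be the functorial resolution by log blow-ups ([Ni, §5], [IT, §3.4]). Then $Z$ is smooth, projective over $\mathcal B_{\mathbb F_p}$, and carries both actions. Its boundary $\{c(h)=0\}$ has normal crossings.

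Since $\mathrm{Pic}\,G=0$, some divisor supported on the boundary of $Z$ is relatively very ample. Sum its $G(\mathbb F_p)$-translates and subtract a large multiple of $\mathrm{div}\,c(h)$. We obtain a relatively very ample divisor $-\Delta$, with $\Delta$ effective, invariant and supported on the boundary. For a large enough multiple, $\mathcal O(-\Delta)=\mathfrak j\,\mathcal O_Z$ for a coherent ideal $\mathfrak j$ on $(\mathrm M_{2g}\times\mathcal B)_{\mathbb F_p}$, and local generators of $\mathfrak j$ embed $Z$ in a relative projective space.

**2.4.** — Let $y\in\mathcal X_0(O_C)$. A frame gives $h\in G(C^\flat)$ and $b\in\mathcal B(O^\flat)$, hence by properness a point $y^\flat\in Z(O^\flat)$. Put
$$\phi(y)=|\mathfrak j(y^\flat)|,$$
the absolute value of a local equation of $\Delta$. It depends only on the isomorphism class of $(\mathcal A_y[p],\eta_y)$ and is $G(\mathbb F_p)$-invariant. It is bounded below by a fixed power of $|p|$.

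**LEMMA 2.4.1.** — *1) There are $q\ge1$ and an integrally closed ideal $\mathfrak a$ on $\mathcal X_0$, containing a power of $p$, such that $|\mathfrak a(y)|=\phi(y)^q$ for all $C$ and $y$.*

*2) Let $\mathcal X$ be the normalized blow-up of $\mathfrak a$. Suppose that $y$ specializes to a closed point of $\mathcal X$, and choose a frame whose reduction to $\kappa$ is defined over $k$. Then $y^\flat$ specializes to a point of $Z(k)$.*

*Proof*: By the valuative criterion, an integrally closed ideal containing a power of $p$ is determined by its absolute values. So we may work on a small connected affine open $\mathrm{Spec}\,\Lambda$ meeting the special fibre.

Let $\Lambda^+$ be the absolute integral closure of $\Lambda$. Its $p$-adic completion is perfectoid; let $\Lambda^\flat$ be the tilt. Modulo $(p,[p^\flat])$, the frames over $W(\Lambda^\flat)$ form a $G$-torsor over $\Lambda^+/p$. This torsor is defined over a finite $\Lambda$-algebra, so it becomes trivial after shrinking $\mathrm{Spec}\,\Lambda$. By completeness we get a frame, hence a point $(h,b)$ over $\Lambda^\flat$. Let $j_i$ be finitely many generators of the pull-back of $\mathfrak j$.

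Choose $n$ such that $\phi^{1/p^n}>|p|$ everywhere. Choose $a_i\in\Lambda^+$ lifting the class of $j_i^{1/p^n}$ in $\Lambda^\flat/p^\flat=\Lambda^+/p$. For *every* extension $\tilde y$ of $y$ to $\Lambda^+$, we have $\max_i|a_i(\tilde y)|=\phi(y)^{1/p^n}$.

Let $c_{il}\in\Lambda$ be the $l$-th elementary symmetric function of the conjugates of $a_i$. The Newton polygon gives
$$\max_{i,l}|c_{il}(y)|^{1/l}=\phi(y)^{1/p^n}.$$
Take $q$ divisible by all the $l$ occurring on a finite cover. The integral closure of the ideal $(p^{qp^n},c_{il}^{\,qp^n/l})$ satisfies 1).

For 2), let $f$ generate $\mathfrak a$ at the closed point of $\mathcal X$. The $a_i(\tilde y)/f(y)^{1/qp^n}$ are roots of monic polynomials whose coefficients are integral, with residues in $k$. Hence the quotients of the $j_i(\tilde y)$ by the largest of them have residues in $k$. The map $\Lambda^+\to\kappa$ also takes values in $k$. So the frame coming from $\Lambda^\flat$, the pair $(h,b)$ and the projective coordinates of $y^\flat$ all reduce to objects defined over $k$. Any other frame as in the statement changes the specialization by an element of $G(k)$. $\square$

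The scheme $\mathcal X$ is a model of $Y$, projective over $\mathcal S$, with an action of $G(\mathbb F_p)$.

**THEOREM 2.4.2.** — *The scheme $\mathcal X$ satisfies (T) at every point of its special fibre.*

## 3. — Proof of Theorem 2.4.2

Fix a point of $\mathcal S(k)$, with $p$-divisible group $X_0$. Let $R_0$ be the completed local ring of $\mathcal S_W$ there. By the Serre–Tate theorem, it classifies the polarized deformations of $X_0$. Fix a frame of $X_0$ over $W$ whose matrix $b_0$ satisfies $c(b_0)=p$.

A *point* of a complete local $W$-algebra means a continuous local $W$-homomorphism to some $O_C$. Let $\mathcal U(C)$ be the set of pairs $y=(X,\eta)$, where $X$ is given by a point of $R_0$ and $\eta$ is a level structure. From now on all frames lift the frame of $X_0$. The specialization $\mathrm{sp}(y)\in Z(\kappa)$ of $y^\flat$ is then well defined.

Fix $z\in Z(k)$ above $b_0$, and put $\mathcal U_z=\mathrm{sp}^{-1}(z)$. We shall identify $\mathcal U_z$ with the set of points of a ring satisfying (T).

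**3.1. The chart.** — Choose $\Omega$ containing $h(z)$. By Lemma 2.3.1, the completed local ring of $\mathcal Z_\Omega\otimes W$ at the image of $z$ is a power series ring over $W[[P]]$, for a toric monoid $P$. Over its reduction modulo $p$, the map $Z\to Z_0$ is given by a regular subdivision of the cone dual to $P$.

Apply the same subdivision over $W$ and complete at $z$. We obtain
$$\mathfrak S=W[[x_0,\dots,x_m]],\qquad \mathfrak S/p=\widehat{\mathcal O}_{Z_k,z},\qquad m=\dim\mathrm{Sp}_{2g},$$
with boundary $x_0\cdots x_r=0$. This ring carries a point $(h,b)$ of $\mathcal H$, with $hb=\widetilde F(h)$.

Write $\tau=c(h)=u\prod_{i\le r}x_i^{n_i}$, with $u$ a unit and $n_i>0$. If some $n_i$ is prime to $p$, we can absorb $u$ into $x_i$. Otherwise, consider the logarithmic vector field $\partial$ on $Z$ given by $\mu$. It satisfies $\partial\tau=\tau$, hence $\partial u=u$, so $du$ does not vanish on the stratum. After a change of coordinates we are in one of two cases:
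$$\text{(I)}\ \ \tau=\prod x_i^{n_i},\ \ p\nmid n_0;\qquad\quad\text{(II)}\ \ \tau=(1+x_m)\prod x_i^{n_i},\ \ r<m,\ \ p\mid n_i\text{ for all }i.$$

Put $\varphi(x_i)=x_i^p$ and
$$E=p+\tau^{p-1},\qquad R=\mathfrak S/E,\qquad S=\mathrm{Spf}\,R.$$
The ring $R$ satisfies (T). Let $\widehat G=\mathrm{Spf}\,W[[v_1,\dots,v_m]]$ be the formal group of $\mathrm{Sp}_{2g}$.

**LEMMA 3.1.1.** — *1) A point $s$ of $R$ is determined by $h(s)\in G(C)$.*

*2) There is a morphism $S\times\widehat G\to S$, written $(s,\gamma)\mapsto s\gamma$, such that $s1=s$ and $h(s\gamma)=h(s)\gamma$. It multiplies each of $x_0,\dots,x_r$ by a unit.*

*Proof*: 1) The matrix $h(s)$ determines $b(s)=h(s)^{-1}\widetilde F(h(s))$, hence a $C$-point of the interior of $\mathcal Z_\Omega$. This determines $s$, because $\mathcal Z_\Omega$ is separated and the subdivision is separated and trivial over the interior.

2) Put $R_1=R[[v]]$. Two divisors of powers of $p$ in $R_1$ which agree modulo $v$ differ by a unit, as each is a unit times a product of $x_0,\dots,x_r$.

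Let $\gamma$ be the universal point of $\widehat G$. Choose $\gamma'\in G(R_1)$ congruent to $F(\gamma)$ modulo $p$ and to $1$ modulo $v$. The points $\widetilde F(h)\gamma'$ and $\widetilde F(h\gamma)$ of $\Omega(R_1)$ agree modulo $p$ and modulo $v$. In their decompositions $wu\delta u'w'$, the diagonal factors therefore differ by units. It follows that
$$\widetilde F(h\gamma)=\gamma_1\widetilde F(h)\gamma_3,\qquad\gamma_1\equiv1\ (\mathrm{mod}\ p),\qquad\gamma_1\equiv\gamma_3\equiv1\ (\mathrm{mod}\ v),$$
with $\gamma_1,\gamma_3\in G(R_1)$.

We have $h^{-1}=h^\dagger/\tau$ and $\tau\mid p$. So $\gamma_2=h^{-1}\gamma_1^{-1}h\gamma$ has entries in $R_1$. It is congruent to $1$ modulo $v$, hence lies in $G(R_1)$.

Translate $(h,b)\in\mathcal H(R_1)$ by $(\gamma_1,\gamma_2,\gamma_3)$. The new point has first component $h\gamma$ and product $\widetilde F(h\gamma)$, so it factors through $\mathcal Z_\Omega$. It agrees with the old point modulo $v$, so its monomials differ from the old ones by units. It therefore defines a local homomorphism $\mathfrak S\to R_1$. This preserves $\tau$, and hence kills $E$. $\square$

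**3.2. A $p$-divisible group on the chart.** — Since $c:\mathcal B\to\mathbb A^1$ is smooth, there is $b_1\in\mathcal B(\mathfrak S)$ with
$$c(b_1)=E,\qquad b_1\equiv b\ (\mathrm{mod}\ p),\qquad b_1\equiv b_0\ (\mathrm{mod}\ x_0,\dots,x_m).$$
By (D3) and (D1), the module $D=\mathfrak S^{2g}$ with Frobenius matrix $b_1$ defines a polarized deformation $X_R$ of $X_0$.

Each row of $h$ is a $\varphi$-equivariant map $f:D\to\mathfrak S/p$. It comes from a section of $X_R[p]$, as follows. The module
$$D'=\{(x,a)\in D\oplus\mathfrak S: f(x)\equiv a\bmod p\}$$
is an extension of $D$ by $p\mathfrak S\simeq\mathfrak S$. By (D3) it defines an extension $X'$ of $\mathbb Q_p/\mathbb Z_p$ by $X_R$; exactness is checked on the closed fibre. The second projection defines a map $\mathbb Q_p/\mathbb Z_p\to X'$ lifting multiplication by $p$. The image of $1/p$ is the required section. We obtain $\eta_R:\mathbb F_p^{2g}\to X_R[p]$, with matrix $h$ modulo $p$.

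For a point $s$ of $R$, choose $x_i^\flat\in O^\flat$ with $(x_i^\flat)^\sharp=x_i(s)$. This gives a map of prisms $[s]:\mathfrak S\to W(O^\flat)$, $x_i\mapsto[x_i^\flat]$. Let $s^\flat$ be its reduction modulo $p$. The matrix attached to $(X_s,\eta_s)$ is $h(s^\flat)$. So $\eta_s$ is a level structure, and $(X_s,\eta_s)\in\mathcal U_z$.

The next estimate is precise enough to include $p=2$.

**LEMMA 3.2.1.** — *Let $s,s'$ be points of $R$, and let $a\in\mathfrak m$ divide all the $x_i(s)$ and $x_i(s')$. Put $\gamma=h(s)^{-1}h(s')$ and $\gamma^\flat=h(s^\flat)^{-1}h(s'^\flat)$. Then*
$$\max(\|\gamma-1\|,|a|)=\max(\|\gamma^\flat-1\|,|a|).$$

*Proof*: Choose $a^\flat$ with $(a^\flat)^\sharp=a$. The maps $[s]$ and $[s']$ agree modulo $[a^\flat]$. Hence
$$[s](h^\dagger)\,\big([s'](h)-[s](h)\big)=[a^\flat]\,\Theta$$
for a matrix $\Theta$ over $W(O^\flat)$. Applying $\theta$, and reducing modulo $p$, gives
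$$\tau(s)(\gamma-1)=a\,\theta(\Theta),\qquad\tau(s^\flat)(\gamma^\flat-1)=a^\flat\,\overline\Theta .$$
The matrices $\theta(\Theta)$ and $\overline\Theta$ agree in $O_C/p=O^\flat/p^\flat$. Since $|\tau(s)|=|\tau(s^\flat)|\ge|p|$, the lemma follows. $\square$

Call an isomorphism $X[p]\to X'[p]$ *strict* if it reduces to the identity over $\kappa$. By (D2), two elements of $\mathcal U(C)$ with matrices $h,h'$ have strictly isomorphic pairs $(X[p],\eta)$ exactly when $\|h^{-1}h'-1\|<1$. The isomorphism is then unique. It preserves the Weil pairing up to a scalar in $\mathbb F_p^\times$, and this scalar is $1$ by strictness.

**LEMMA 3.2.2.** — *An element $y=(X,\eta)$ of $\mathcal U(C)$ lies in $\mathcal U_z$ if and only if $(X[p],\eta)$ is strictly isomorphic to some $(X_s[p],\eta_s)$. Given one such $s$, the others are exactly the $s\gamma$ with $\gamma\in\widehat G(O_C)$.*

*Proof*: The condition is sufficient, since $Z$ is $G$-equivariant. The last assertion follows from Lemmas 3.2.1 and 3.1.1. Note here that the multiplier of $h(s)^{-1}h(s')$ is a $(p-1)$-th root of unity, so it is $1$ when this matrix is congruent to $1$.

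Conversely, let $y\in\mathcal U_z$, with matrix $h_y$ and $\tau_y=c(h_y)$. The multiplier $\xi$ of its Frobenius matrix over $W(O^\flat)$ generates $\ker\theta$ and maps to $p$ in $W(\kappa)$. So $\xi=[\tau_y^{p-1}]+p[\xi_1]+\cdots$ with $\xi_1\in1+\mathfrak m^\flat$. It follows that $(\tau_y^\sharp)^{p-1}\in-p(1+\mathfrak m)$. After changing the frame by $\mu([u])$ for a suitable $u\in1+\mathfrak m^\flat$, we have $(\tau_y^\sharp)^{p-1}=-p$.

The point $y^\flat$ is a homomorphism $\mathfrak S/p\to O^\flat$, say $x_i\mapsto y_i$. In case (I), $x_i\mapsto y_i^\sharp$ defines a point $s$ of $R$, and we may take $s^\flat=y^\flat$.

In case (II), make the same choices for $i<m$, and put $x_m(s)=(1+y_m)^\sharp-1$. Again $\tau(s)=\tau_y^\sharp$, so $s$ is a point of $R$. The element $[1+y_m]-1-[x_m^\flat]$ lies in $\ker\theta$ and maps to $0$ in $W(\kappa)$. It is therefore $\xi$ times an element mapping to $0$ in $W(\kappa)$, so $|y_m-x_m^\flat|<|p|$. Thus $\|h(s^\flat)-h_y\|<|p|$. As $\|h_y^{-1}\|\le|p|^{-1}$, we get $\|h_y^{-1}h(s^\flat)-1\|<1$. $\square$

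**3.3. Varying the $p$-divisible group.** — Let $X^{\rm u}$ be the universal group over $R_0$. Over $\mathrm{Spec}(R\widehat\otimes_WR_0)$, let $\mathcal T$ be the scheme of isomorphisms $\iota:X_R[p]\to X^{\rm u}[p]$ which respect the Weil pairings. It is affine of finite type. Let $\widetilde R$ be its completed local ring at the identity of $X_0[p]$, and put $\widetilde S=\mathrm{Spf}\,\widetilde R$.

**LEMMA 3.3.1.** — *$\widetilde R\simeq R[[w_1,\dots,w_d]]$.*

*Proof*: Put $H=X_0[p]$. A tangent vector to $\widetilde S$ over $S$ is a first-order deformation of $X_0$, together with a trivialization of its $p$-torsion. Such a deformation is trivial [Il, 4.4]. The vector is therefore an automorphism $1+f$ of $H\otimes k[\epsilon]$, with $f\equiv0$ modulo $\epsilon$.

Write the Weil pairing as $\langle fx,y\rangle=1+\epsilon\beta(x,y)$. Then $\beta$ determines $f$ and lies in $\mathrm{Hom}(H,\mathbb G_a)^{\otimes2}$. The automorphism respects the pairing exactly when $\beta$ is symmetric. Since $\mathrm{Hom}(H,\mathbb G_a)$ has dimension $g$, the symmetric tensors have dimension $d$ in every characteristic. So $\widetilde R$ is a quotient of $R[[w_1,\dots,w_d]]$.

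On the other hand, $\mathcal T[1/p]$ is étale over $\mathrm{Spec}(R\widehat\otimes R_0)[1/p]$. The deformation $X_R$, with $\iota=1$, shows that our point is a specialization of a point of $\mathcal T[1/p]$. By the dimension formula, $\dim\widetilde R\ge\dim(R\widehat\otimes R_0)=\dim R+d$. This proves the lemma. $\square$

The points of $\widetilde R$ are the triples $(s,X,\iota)$ with $\iota$ strict and compatible with the pairings. Put $\pi(s,X,\iota)=(X,\iota\eta_s)$. By Lemma 3.2.2, $\pi$ maps $\widetilde S(O_C)$ onto $\mathcal U_z(C)$.

Consider the pull-backs of $X_R[p]$ to $R[[v]]$ by $(s,\gamma)\mapsto s$ and $(s,\gamma)\mapsto s\gamma$. Their level structures identify them over $R[[v]][1/p]$. At every point, this identification extends to a strict isomorphism. Apply (J) to its matrix on the Hopf algebras, and to the inverse matrix: it extends to an isomorphism over $R[[v]]$.

Composing $\iota$ with this isomorphism lifts the morphism of Lemma 3.1.1 to $\widetilde S\times\widehat G\to\widetilde S$. By Lemma 3.2.2, the fibre of $\pi$ through $\tilde s$ is $\{\tilde s\gamma:\gamma\in\widehat G(O_C)\}$.

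**LEMMA 3.3.2.** — *The orbit map $\widehat G_k\to\widetilde S$ of the closed point is injective on tangent spaces.*

*Proof*: Suppose that it kills a nonzero vector, and lift that vector to $v_0\in W^m$. Take a point $\tilde s=(s,X,\iota)$. Choose $\epsilon\in\mathfrak m$ such that $a=\epsilon^2$ divides the values at $\tilde s$ of the whole maximal ideal of $\widetilde R$. Let $\gamma\in\widehat G(O_C)$ have coordinates $\epsilon v_0$, so that $\|\gamma-1\|=|\epsilon|$.

By the choice of $v_0$, both $\tilde s$ and $\tilde s\gamma=(s',X,\iota')$ reduce modulo $a$ to the constant point $\widetilde R\to k\to O_C/a$. So the isomorphism $\iota'^{-1}\iota:X_s[p]\to X_{s'}[p]$ is the identity modulo $a$. It carries $\eta_s$ to $\eta_{s'}$, so its matrix is $\gamma^\flat=h(s^\flat)^{-1}h(s'^\flat)$.

Evaluate $\mathbb D$ on the prism $(W(O^\flat)/[a^\flat],(p))$ over $O_C/a$, on which $[s]$ and $[s']$ coincide. We obtain $\gamma^\flat\equiv1$ modulo $a^\flat$. Lemma 3.2.1 now gives $\|\gamma-1\|\le|\epsilon|^2$, a contradiction. $\square$

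The elements $x_0,\dots,x_m,w_1,\dots,w_d$ form a regular system of parameters of $\widetilde R$. By the lemma, $m$ of them restrict to coordinates on $\widehat G_k$. Let $R_z$ be the quotient of $\widetilde R$ by these $m$ parameters.

None of $x_0,\dots,x_r$ is among them, since these vanish on the orbit. In case (II), $x_m$ is not among them either. Indeed $\tau$ is invariant, so the action multiplies $1+x_m$ by a $p$-th power, and $dx_m$ vanishes on the orbit. Thus **$R_z$ satisfies (T)**. It has dimension $d+1$.

The morphism $\mathrm{Spf}\,R_z\times\widehat G\to\widetilde S$ is bijective on cotangent spaces, and both rings are regular and complete. So it is an isomorphism. Consequently, **for every $C$, the map $\pi$ is a bijection from the points of $R_z$ onto $\mathcal U_z(C)$.**

**3.4. End of the proof.** — The ring $R_z$ is a normal $R_0$-algebra, with a level structure over $R_z[1/p]$. This defines a morphism $\mathrm{Spec}\,R_z\to\mathcal X_{0,W}$.

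On the points of $R_z$, the function $\phi^q$ is the absolute value of a product $f$ of powers of $x_0,\dots,x_r$. By (J), $f^{-1}\mathfrak aR_z$ is an ideal of $R_z$. It has absolute value $1$ at each point, so it is the unit ideal. Our morphism therefore lifts to $\mathcal X_W$. Let $x(z)\in\mathcal X(k)$ be the image of the closed point.

For $x\in\mathcal X(k)$, let $]x[$ be the Berkovich generic fibre of $\widehat{\mathcal O}_{\mathcal X_W,x}$. The generic fibre of $R_z$ maps to $]x(z)[$. This is a morphism between smooth spaces without boundary, of the same dimension, and it is injective on geometric points. By [Be, 3.1.10] it is locally finite. It is then flat, and of degree $1$ because the characteristic is $0$. So it is an open immersion.

Now let $x$ be any $k$-point of $\mathcal X$ above the chosen point of $\mathcal S$. By Lemma 2.4.1, each point of $]x[$ lies in some $\mathcal U_z$ with $z\in Z(k)$, and then $x(z)=x$. So $]x[$ is the disjoint union of the open sets attached to these $z$.

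As $]x[$ is connected, there is exactly one such $z$, and $]x[$ is the generic fibre of $R_z$. By (J),
$$\widehat{\mathcal O}_{\mathcal X_W,x}\simeq R_z .$$
Hence (T) holds at all closed points of the special fibre of $\mathcal X$, and therefore at all its points. $\square$

## 4. — Application: projective models of $\overline Y$

**4.1.** — Let $\overline{\mathcal X}_0$ be the normalization of $\overline{\mathcal S}$ in $Y$. It is projective over $\mathbb Z_p$ [FC, V.5.8], with generic fibre $\overline Y$. We recall its structure at the boundary; see also [PS, Appendix A].

Let $x_0$ be a $k$-point of the boundary, with abelian part of dimension $g'$ and toric rank $f=g-g'$. Primes will denote the objects of genus $g'$. For $g'=0$, the schemes $\mathcal S'$ and $\mathcal X'_0$ are those of primitive roots of unity of order $N$ and $Np$.

For $n=N$ or $Np$, let $\Xi_n$ be the Faltings–Chai torus torsor over $\mathrm{Hom}(\frac1n\mathbb Z^f,\mathcal A')$. It classifies polarized $1$-motives with abelian part $\mathcal A'$, together with a symmetric $n$-division of their periods. Let $\overline\Xi_n$ be its torus embedding for the cone of $x_0$. Both embeddings are smooth over $\mathcal S'$, with relative normal crossings boundary, and $\overline\Xi_{Np}\to\overline\Xi_N$ is finite.

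By [FC, III.7 and IV.5–6], the completed local ring of $\overline{\mathcal S}_W$ below $x_0$ is a completed local ring of $\overline\Xi_{N,W}$. Off the boundary, $\mathcal A[p]$ is the $p$-torsion of the $1$-motive. The level $p$ cover is a disjoint union of copies of $Y'\times_{\mathcal S'}\Xi_{Np}$, permuted by $G(\mathbb F_p)$.

The scheme $\mathcal X'_0\times_{\mathcal S'}\overline\Xi_{Np}$ is normal and finite over $\overline\Xi_N$. So the completed local ring $\Lambda$ of $\overline{\mathcal X}_{0,W}$ at $x_0$ has the following description.

(B1) $\Lambda$ is a completed local ring of $(\mathcal X'_0\times_{\mathcal S'}\overline\Xi_{Np})_W$, compatibly with the boundaries. Let $x_0'$ be the image of its closed point in $\mathcal X'_{0,W}$.

(B2) Let $U$ be the complement of the boundary in $\mathrm{Spec}\,\Lambda$. On $U$, the division of the periods gives a splitting
$$\mathcal A[p]\simeq(\mathbb Z/p)^f\times\mathcal A'[p]\times\mu_p^f .$$
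Up to $G(\mathbb F_p)$, the structure $\eta$ is the product of the identity, of $\eta'$, and of the root of unity determined by $\eta'$.

**4.2. Proof of Theorem B, 1).** — Let $\overline{\mathfrak a}$ define the schematic closure of $V(\mathfrak a)$ in $\overline{\mathcal X}_0$. Let $\overline{\mathcal X}$ be its normalized blow-up. This is a projective equivariant model of $\overline Y$ over $\overline{\mathcal S}$, and it contains $\mathcal X$. We must study it above $x_0$.

Let $E_{\rm can}$ be the canonical lift to $W$ of an ordinary elliptic curve. Then $E_{\rm can}[p]=\mathbb Z/p\times\mu_p$. With product level structures, $\mathcal A'\mapsto E_{\rm can}^f\times\mathcal A'$ defines a morphism $\mathcal X'_{0,W}\to\mathcal X_{0,W}$. Let $\mathfrak b$ be the integral closure of the pull-back of $\mathfrak a$, and let $\mathcal V\to\mathcal X'_{0,W}$ be the normalized blow-up of $\mathfrak b$.

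Both morphisms $U\to\mathcal X_0$ and $U\to\mathcal X'_{0,W}$ are regular. So the ideals $\mathfrak a\mathcal O_U$ and $\mathfrak b\mathcal O_U$ are integrally closed. They have the same absolute value at every $O_C$-point of the scheme $U$. Indeed, this follows from (B2), because $\phi$ depends only on the $p$-torsion with its level structure. Hence the two ideals are equal, and
$$U\times_{\mathcal X_0}\mathcal X=U\times_{\mathcal X'_{0,W}}\mathcal V .$$
This scheme satisfies (T), by Theorem 2.4.2 and 1.1. The fibre of $U$ over $x'_0$ is nonempty. So, by 1.1 again, $\mathcal V$ satisfies (T) at all points above $x'_0$.

By (B1), an equation of the boundary is a nonzerodivisor on $\Lambda/\mathfrak b\Lambda$. Schematic closure commutes with flat base change, so $\overline{\mathfrak a}\Lambda=\mathfrak b\Lambda$. The completed local rings of $\overline{\mathcal X}_W$ at closed points above $x_0$ are therefore power series rings over completed local rings of $\mathcal V$. The boundary is defined by a product of some of the new variables. This gives regularity, normal crossings and log smoothness. $\square$

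**4.3. Proof of Theorem B, 2) and 3).** — Give $\overline{\mathcal X}$ the log structure of its special fibre alone. By 4.2 it is log smooth over $\mathbb Z_p$, and so is each intersection of branches of the boundary. After barycentric log blow-ups, the special fibre has strict normal crossings and defines a compact rational polyhedral complex.

By the theorem of Knudsen, Mumford and Waterman [KKMS, III.4.1], some dilation of this complex, by an integer $e$, has a projective unimodular triangulation. Make the saturated base change to $\mathbb Z_p[p^{1/e}]$, followed by the log blow-up given by this triangulation.

The result is projective and log smooth, with generic fibre $\overline Y\otimes\mathbb Q_p(p^{1/e})$. Its maps of characteristic monoids are diagonals $\mathbb N\to\mathbb N^{r+1}$. It is therefore semi-stable. The equations of the boundary remain independent coordinates, since the modification is pulled back from the toric charts. This proves 2).

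For 3), a model as in 1) is proper and log smooth for the log structure of its special fibre. By [Na], wild inertia then acts trivially on the $\ell$-adic cohomology of its geometric generic fibre, for $\ell\ne p$. In level $Np^a$, the Weil pairing indexes the geometric components by the primitive $Np^a$-th roots of unity. For $a\ge2$, wild inertia permutes these nontrivially, so it acts nontrivially on $H^0$. $\square$

*Remarks*: 1) By the same theorem of [Na], the $\ell$-adic cohomology of $\overline Y$ is tamely ramified at $p$.

2) Let $n\ge3$ be squarefree, with $n/p\ge3$ for every prime $p\mid n$. The ideals $\overline{\mathfrak a}$ contain powers of $p$, so the constructions at the various $p\mid n$ glue to the Faltings–Chai model over $\mathbb Z[1/n]$. The compactified Siegel variety of principal level $n$ thus has a proper regular log smooth model over $\mathbb Z$. Applying [KKMS] to the disjoint union of the complexes gives a semi-stable model over the ring of integers of $\mathbb Q(n^{1/e})$, for some $e$.
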